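\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}
\title[Continuity in the classical Monge problem]{Continuity in the classical Monge problem in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the classical Monge problem, a density $f$ is moved onto a density $g$ at least total Euclidean distance. If $f$ and $g$ are positive and H\"older continuous on convex domains of $\R^3$ with disjoint closures, then the monotone optimal map is shown to be a locally bi-H\"older homeomorphism away from the endpoints of the transport rays, and the transport density is shown to be continuous in both domains. This extends to space a planar theorem of Fragal\`a, Gelli and Pratelli; the extension is false for densities which are only continuous. In the plane we remove the separation of the supports. For continuous densities, the transport density is continuous outside countably many segments, and if the target is convex, the monotone map is continuous outside a countably rectifiable set. On a common convex domain, every discontinuity is a jump across a ray along which $f-g$ changes sign at least three times.
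\end{abstract}

\maketitle

\section{Introduction}

Given two non-negative, compactly supported functions $f,g\in L^1(\R^n)$ with the same integral, Monge's problem asks for a minimizer of
\begin{equation}\label{monge}
\inf_{T_\#f=g}\int_{\R^n}|T(x)-x|\,f(x)\,dx .
\end{equation}
Minimizers exist \cite{EG,CFM,TW,Am}. They move mass along the \emph{transport rays} of a $1$-Lipschitz potential $u$, and exactly one of them, the \emph{monotone map}, is nondecreasing on each ray \cite{FM}. All of them generate the same \emph{transport density} $\sigma\geq0$, which solves
$$\operatorname{div}(\sigma\nabla u)=f-g,\qquad |\nabla u|=1\ \text{ on }\{\sigma>0\},$$
and which is bounded when $f$ and $g$ are \cite{FM,DP}.

Much less is known about the continuity of $T$ and $\sigma$. Fragal\`a, Gelli and Pratelli \cite{FGP} consider positive continuous densities with disjoint convex supports in $\R^2$. They prove that the monotone map is continuous away from the endpoints of the rays, and they obtain the continuity of $\sigma$. Li, Santambrogio and Wang \cite{LSW2} prove a second planar continuity theorem, under other conditions on the domains and the densities. On the negative side, smooth positive densities may produce a map which is not Lipschitz \cite{LSW1}, continuous ones a map which is not H\"older \cite{CI}, and $\sigma$ does not inherit Sobolev regularity from the data \cite{Dw}. The continuity problem for $T$ is raised in \cite{LSW1,CI}, and the one for $\sigma$ in \cite{BBD}. To our knowledge, the literature contains no continuity theorem for $n\geq3$, and none for general densities in the plane. The partial regularity theory of \cite{DF,CLLLW} does not apply, because the mixed Hessian of $|x-y|$ is degenerate.

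Our first aim is to prove the theorem of \cite{FGP} in $\R^3$. Let $f$ and $g$ be positive and $C^{0,\alpha}$ on convex domains $\Omega,\Lambda\subset\R^3$ with disjoint closures. We show that the endpoints of the rays form relatively closed null subsets of $\Omega$ and $\Lambda$, and that $T$ is a bi-$C^{0,\alpha}_{loc}$ homeomorphism between their complements. Moreover, $\sigma$ is continuous in $\Omega\cup\Lambda$, and in all of $\R^3$ if one domain is strictly convex; see Theorem \ref{main3}. In contrast with the plane, continuity of the densities is not enough (Proposition \ref{sharp}). In the plane the balance of mass on a ray determines the Jacobian of the family of rays. In space it is only a fully nonlinear equation for a $C^{1,1}$ function, and this equation is nonlocal, since a ray stops when it runs into other rays. The main step is a Liouville theorem for it (Theorem \ref{liou}).

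Our second aim is to describe the discontinuities in the plane when the supports overlap. For continuous densities on open sets whose boundaries have finite length, we prove that $\sigma$ is continuous outside countably many segments (Theorem \ref{main2}). If the target is convex, then $T$ is continuous outside a countably $1$-rectifiable set (Theorem \ref{map2}). If $\Omega\subset\Lambda$ are both convex, the only discontinuities in $\Omega$ are jumps across countably many rays, along each of which $f-g$ takes the signs $+,-,+,-$. In particular, $T$ is then continuous whenever $\{f>g\}$ or $\{f<g\}$ is convex (Corollary \ref{cor2}). The exceptional rays cannot be dropped from these statements (Remark \ref{jump}).

The attention to grazing rays comes from Indrei's work \cite{In} on the partial transport problem with quadratic cost. There, a localization lemma identifies a limiting contact set as a half-line, and shows that regularity can fail only if this half-line grazes the active region. The grazing half-lines are then shown to be few, because each of them has a side free of competitors. Here the transport rays take the place of these half-lines. In space, we show that a ray which enters one domain cannot merely graze the other (Lemma \ref{local}), and that all remaining rays through the domains are regular. In the plane, we show that the region between two nearby rays is foliated by rays (Lemma \ref{beam}), so that a singular ray has to be the edge of such a foliation. No theorem of \cite{In} is used, since none applies to the cost in \eqref{monge}.

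In \S\ref{S2} we fix notation and recall known facts. \S\ref{S3} treats the three-dimensional problem, \S\ref{S4} the planar singular set, and \S\ref{S5} lists what remains open. A perturbation argument needed in \S\ref{S3} is given in the appendix.

\section{Preliminaries}\label{S2}

\subsection{Notation}

\begin{dfn}
Let $u$ be $1$-Lipschitz. An oriented segment $[x,y]$ is \emph{calibrated} if $u(y)-u(x)=|y-x|$. A \emph{ray} is a maximal nondegenerate calibrated segment. Its \emph{interior} is the ray without its endpoints.
\end{dfn}

\noindent Limits of calibrated segments are calibrated. By the strict triangle inequality, an interior point of a ray lies on no other ray.

\begin{dfn}
Let $F$ be a bounded function on a segment of $\R^n$, parametrized by arclength $t\in[a,b]$. A \emph{profile} on the segment is a pair $(J,m)$, where $J$ is a product of $n-1$ affine functions which are positive on $(a,b)$, and
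$$m(t)=\int_a^tFJ\geq0\quad\text{on }[a,b],\qquad m(b)=0 .$$
\end{dfn}

\noindent If $t$ lies in the first half of $[a,b]$ and $t'<t$, then $J(t')\leq2^{n-1}J(t)$. Arguing symmetrically in the second half, we obtain
\begin{equation}\label{ends}
m(t)/J(t)\leq2^{n-1}\|F\|_{\infty}\min\{t-a,b-t\}.
\end{equation}

For a convex function $\varphi$, we write $\varphi^*$ for its Legendre transform and $M_\varphi(A)=|\partial\varphi(A)|$ for its Monge-Amp\`ere measure. The absolutely continuous part of $M_\varphi$ has density $\det D^2\varphi$.

\subsection{Setup}

Throughout, $f,g\geq0$ are bounded and have the same integral, the sets $\Omega:=\{f>0\}$ and $\Lambda:=\{g>0\}$ are open and bounded, and
$$F:=f-g .$$
We denote the monotone map by $T$. We fix a Kantorovich potential, that is, a $1$-Lipschitz function $u$ on $\R^n$ for which $[x,T(x)]$ is calibrated for a.e.\ $x\in\Omega$. Unbounded rays are cut off by a large ball when convenient. The following description in ray coordinates is standard; see \cite{CFM,FM} and also \cite{TW,Am}.

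\begin{thm}\label{structure}
There is a set $G$ of full measure, made of points which lie on no ray and of the interiors of a family of rays, with the following properties. At the points of the first kind, $F=0$, $\sigma=0$, and $T(x)=x$ if $x\in\Omega$. Each ray of the family carries a profile $(J,m)$, where $J$ is the Jacobian of the ray coordinates. On such a ray $\sigma=m/J$, and at its points in $\Omega$,
\begin{equation}\label{Tformula}
T(t)\geq t,\qquad\int_t^{T(t)}gJ=m(t).
\end{equation}
The field $V:=\sigma\nabla u$ satisfies $\operatorname{div}V=F$ in the sense of distributions.
\end{thm}

\subsection{Tools}

Parts (a) and (b) below are the comparison principle, the solvability of the Dirichlet problem and Alexandrov's estimate \cite[Chapter 2]{Fi}. For (c) see \cite[Lemma 2.2]{Mo}.

\begin{thm}\label{MA}
(a) Let $\varphi,w\in C(\overline{B_1})$ be convex and let $O\subset B_1\subset\R^2$ be open. If $M_\varphi\geq M_w$ in $O$ and $\varphi\leq w$ on $\partial O$, then $\varphi\leq w$ in $O$.\\
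(b) For bounded $h\geq0$ there is a convex $\chi\in C(\overline{B_1})$ with $M_\chi=h\,dx$, $\chi=0$ on $\partial B_1$, and $0\geq\chi\geq-C(\int_{B_1}h)^{1/2}$.\\
(c) If $\varphi\geq0$ is convex on $\R^2$ and $\det D^2\varphi\geq c>0$ a.e., then $|\{\varphi<s\}|\leq C(c)s$ for all $s>0$.
\end{thm}

\section{The $C^{0,\alpha}_{loc}$ regularity theory in space}\label{S3}

\noindent\textbf{Assumption 1:} The domains $\Omega,\Lambda\subset\R^3$ are convex and have disjoint closures. The restrictions of $f$ and $g$ to them belong to $C^{0,\alpha}(\overline\Omega)$ and $C^{0,\alpha}(\overline\Lambda)$, where $0<\alpha<1$.\\

We choose coordinates so that $\overline\Omega\subset\{x_3<0\}$ and $\overline\Lambda\subset\{x_3>0\}$, and we identify $H:=\{x_3=0\}$ with $\R^2$. The first step is to encode all rays in one function on $H$. The interpolation used for this is Ilmanen's lemma \cite{Il}.

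\begin{lem}\label{trace}
There is a bounded $U\in C^{1,1}(H)$ with $\sup|\nabla U|<1$ such that
\begin{equation}\label{ext}
u(x)=\max_{z\in H}\big(U(z)-|x-z|\big),\qquad u(y)=\min_{z\in H}\big(U(z)+|y-z|\big)
\end{equation}
for $x\in\Omega$ and $y\in\Lambda$.
\end{lem}

\begin{proof}
On $H$ let
$$U_+(z):=\min_{x\in\overline\Omega}\big(u(x)+|x-z|\big),\qquad U_-(z):=\max_{y\in\overline\Lambda}\big(u(y)-|y-z|\big).$$
Then $U_-\leq u\leq U_+$, with equality where a calibrated segment from $\Omega$ to $\Lambda$ crosses $H$. Hence any $U$ between $U_-$ and $U_+$ satisfies \eqref{ext}. For large $C$, the truncations $\tilde U_-:=\max\{U_-,-C\}\leq\tilde U_+:=\min\{U_+,C\}$ are bounded and $L$-Lipschitz with $L<1$. For large $c$, the function $\tilde U_-+c|z|^2$ is convex and $\tilde U_+-c|z|^2$ is concave. Set
$$U(z):=\inf\Big\{\sum_i\theta_i\big(\tilde U_+(z+h_i)+c|h_i|^2\big):\ \theta_i\geq0,\ \sum_i\theta_i=1,\ \sum_i\theta_ih_i=0\Big\}.$$
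As an infimum, $U$ is $L$-Lipschitz and semiconcave. Also $U+c|z|^2$ is the convex envelope of $\tilde U_++c|z|^2$. Thus $U\in C^{1,1}$ and $\tilde U_-\leq U\leq\tilde U_+$.
\end{proof}

We redefine $u$ by \eqref{ext} in the two half-spaces; it is still a Kantorovich potential. For $z\in H$ and $h\neq0$ let
\begin{gather*}
e(z):=\big(\nabla U(z),\sqrt{1-|\nabla U(z)|^2}\big),\qquad\Xi(z):=\big(\Id-\nabla U(z)\otimes\nabla U(z)\big)^{-1/2},\\
Q(z,h):=2\,\frac{U(z+h)-U(z)-\nabla U(z)\cdot h}{|h|^2-(U(z+h)-U(z))^2},\qquad\kappa^\pm(z):=\sup_h\big(\pm Q(z,h)\big),\\
I(z):=\{t:\ 1+tQ(z,h)\geq0\text{ for all }h\},\qquad R_z:=\{z+te(z):t\in I(z)\}.
\end{gather*}
The function $Q$ is bounded and tends to $0$ as $|h|\to\infty$. So $I(z)$ has endpoints $-a(z)$ and $b(z)$, where $a:=1/\kappa^+$ and $b:=1/\kappa^-$ are upper semicontinuous with values in $(0,\infty]$. The numerator and denominator of $Q$ are $C|h|$-Lipschitz in $z$, and the denominator is comparable to $|h|^2$. Therefore
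\begin{equation}\label{Qlip}
|Q(z,h)-Q(z',h)|\leq C|z-z'|/|h| .
\end{equation}
Where $U$ is twice differentiable we put $B:=\Xi\,D^2U\,\Xi$. Its eigenvalues are limits of $Q(z,h)$ as $h\to0$, so $\Id+tB(z)\geq0$ for $t\in I(z)$.

\begin{lem}\label{equation}
A point $z\in H$ realizes the extremum in \eqref{ext} at $x\notin H$ if and only if $x\in R_z$. It is the only such point if $x$ is interior to $R_z$. For a.e.\ $z\in H$,
\begin{equation}\label{eq}
\int_{I(z)}F(z+te(z))\det(\Id+tB(z))\,dt=0 .
\end{equation}
\end{lem}

\begin{proof}
Let $x_3<0$; the other case is symmetric. The first order condition at $z$ says that $x=z-re(z)$ with $r>0$. Put $\delta:=U(z+h)-U(z)$. Maximality means that $|h+re(z)|\geq r+\delta$ for all $h$. Since $|h+re(z)|\geq|h|-r\geq-(r+\delta)$ in any case, we may square, and the condition becomes $rQ(z,h)\leq1$. It is strict if $r<a(z)$.

The extremum is attained at a single point $\pi(x)$ wherever $u$ is differentiable, and $\pi(T(x))=\pi(x)$ a.e.\ in $\Omega$. Hence
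\begin{equation}\label{weak}
\int F(x)\,\phi(\pi(x))\,dx=0\qquad\text{for all bounded Borel }\phi .
\end{equation}
The locally Lipschitz map $(z,t)\mapsto z+te(z)$, $t\in I(z)$, covers almost every point exactly once. The projections $v_j$ of the coordinate vectors of $H$ onto $e^\perp$ have Gram matrix $\Xi^{-2}$, and $\partial_ie\cdot v_j=\partial_{ij}U$. So the Jacobian is $\det\Xi^{-1}\det(\Id+tB)$, and \eqref{eq} follows from \eqref{weak} and the area formula.
\end{proof}

\begin{dfn}
A point $z\in H$ is \emph{active} if the interior of $R_z$ meets both $\Omega$ and $\Lambda$.
\end{dfn}

\begin{lem}\label{local} (Localization)
If the interior of $R_{z_0}$ meets $\Omega\cup\Lambda$, then $z_0$ is active.
\end{lem}

\begin{proof}
Write $e=e(z_0)$. By symmetry, assume that $x_0=z_0-r_0e\in\Omega$ with $r_0<a(z_0)$, and that the interior of $R_{z_0}$ misses $\Lambda$. Let $s(y):=(y-z_0)\cdot e$ and $b:=\min\{b(z_0),1+\sup_\Lambda|s|\}$. The line $z_0+\R e$ misses the open convex set $\Lambda\cap\{s<b\}$. So there is a unit vector $\nu\perp e$ with $\nu\cdot(y-z_0)\leq0$ on this set.

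Fix a small $\delta\in(0,a(z_0)-r_0)$. For small $\xi\perp e$, $\xi\neq0$, let $R_z$ contain $x=x_0+\xi$. By Lemma \ref{equation}, $z\to z_0$ as $\xi\to0$. Suppose that $y=z_0+se+\eta\in R_z\cap\Lambda$, with $\eta\perp e$ and $s\leq b-\delta$. The points $x'=x_0-\delta e$ and $y'=z_0+(s+\delta)e$ lie on $R_{z_0}$. Since $u$ is $1$-Lipschitz, $|x-y|+|x'-y'|\leq|x-y'|+|x'-y|$. With $l=s+r_0$ this gives
$$\sqrt{l^2+|\xi-\eta|^2}-l\leq\frac{|\xi|^2+|\eta|^2}{2(l+\delta)} .$$
For $\xi$ small, $\eta$ is small too, and we get $\xi\cdot\eta\geq c\delta(|\xi|^2+|\eta|^2)$. If $\xi/|\xi|$ is within $c\delta$ of $\nu$, this forces $\nu\cdot\eta>0$, which is impossible.

Thus, for small $\xi$ in an open cone, $R_z\cap\Lambda\subset\{s>b-\delta\}$. By upper semicontinuity of $b(\cdot)$, this intersection has length at most $3\delta$. So the contribution of $g$ to \eqref{eq} is at most $C\delta$. The contribution of $f$ is at least a constant independent of $\delta$, because $\det(\Id-rB(z))\geq(1-r/|x-z|)^2$ for $0<r<|x-z|$. Finally, these points $z$ form a set of positive measure, since a Lipschitz image of this set contains an open subset of $x_0+e^\perp$. For small $\delta$ this contradicts \eqref{eq}.
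\end{proof}

For a function $W$ on $\R^2$ with Lipschitz gradient, define
\begin{gather*}
Q_W(\zeta,h):=2\big(W(\zeta+h)-W(\zeta)-\nabla W(\zeta)\cdot h\big)/|h|^2,\\
I_W(\zeta):=\{t:1+tQ_W(\zeta,h)\geq0\text{ for all }h\}.
\end{gather*}

\begin{lem}\label{blow}
Let $z_0$ be active, and evaluate $e,\Xi,a,b$ at $z_0$. Let $W$ be a locally uniform limit, along a sequence $\rho\to0$, of
$$U_\rho(\zeta):=\rho^{-2}\big(U(z_0+\rho\Xi\zeta)-U(z_0)-\rho\nabla U(z_0)\cdot\Xi\zeta\big).$$
Put $F_0(t):=F(z_0+te)$ for $-a<t<b$ and $F_0(t):=0$ otherwise. Then $-1/b\leq Q_W(0,\cdot)\leq1/a$, and for a.e.\ $\zeta$,
\begin{equation}\label{eqW}
\int_{I_W(\zeta)}F_0(t)\det(\Id+tD^2W(\zeta))\,dt=0 .
\end{equation}
\end{lem}

\begin{proof}
The first assertion holds because $Q(z_0,\rho\Xi h)\to Q_W(0,h)$. Identify $\R^2$ isometrically with $e^\perp$ by sending $\zeta$ to the projection of $\Xi\zeta$. In \eqref{weak} take $\phi(z_0+\rho\Xi\zeta)=\chi(\zeta)$ with $\chi\in C_c(\R^2)$, and substitute $x=z_0+te+\rho\xi$. The integrand is bounded and is supported in a fixed bounded set of $(\xi,t)$. Since the line through $z_0$ crosses both convex domains, $F(x)\to F(z_0+te)$ for a.e.\ $t$. If $t\notin I(z_0)$, the integrand vanishes for small $\rho$, by upper semicontinuity of $a$ and $b$.

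Let $-a<t<0$, and let $z_0+\rho\Xi\zeta$ be a maximizer in \eqref{ext} at $x$. Then $\rho\zeta\to0$ by Lemma \ref{equation}. Up to a constant, the function being maximized equals
$$\rho^2\Big(U_\rho(\zeta)-(1+o(1))\frac{|\zeta-\xi|^2}{2|t|}\Big)\qquad\text{as }\rho\to0,\ \rho\zeta\to0,$$
while $U_\rho(\zeta)\leq(1/a+o(1))|\zeta|^2/2$. Hence the maximizers stay bounded. They converge to the maximizer of $W-|\cdot-\xi|^2/(2|t|)$ whenever it is unique, which is the case for a.e.\ $\xi$. This maximizer is characterized by $\xi=\zeta+t\nabla W(\zeta)$ and $t\in I_W(\zeta)$. The case $0<t<b$ is symmetric. Dominated convergence and the area formula give \eqref{eqW}.
\end{proof}

To classify the solutions of \eqref{eqW} we need a Phragm\'en-Lindel\"of principle.

\begin{lem}\label{gap}
For each $K\geq1$ there is $\eps>0$ with the following property. Let $w,\varphi$ be convex on $\R^2$ with $|p|^2/K\leq w(p)\leq\varphi(p)\leq K|p|^2$. Let $O:=\{\varphi>w\}$ and $\omega\geq1$. If $M_w\leq\omega\,dp$ and $\det D^2\varphi\geq\omega$ a.e.\ in $O$, and if $\omega|O\cap B_R|\leq\eps R^2$ for all $R>0$, then $O=\emptyset$.
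\end{lem}

\begin{proof}
Let $h:=\sup_{B_1}(\varphi-w)$. Both functions are $C(K)$-Lipschitz in $B_2$, so $h\leq C\sqrt\eps$, and we may assume that $s:=2Kh\leq1$. Choose $\theta=\theta(K)$ so small that every supporting affine function $\ell$ of $\varphi$ at a point $p_0\in B_\theta$ satisfies $\varphi-\ell\geq1/(2K)$ on $\partial B_1$. Let $\chi$ be given by Theorem \ref{MA}(b) for the density $\omega1_O$, and set
$$\tilde\varphi:=(1-s)\varphi+s\ell+s\chi .$$
Then $\tilde\varphi\leq w$ on $\partial(O\cap B_1)$. By the concavity of $\det^{1/2}$, we have $\det D^2\tilde\varphi\geq\omega$ a.e.\ in $O\cap B_1$. Theorem \ref{MA}(a) gives $\tilde\varphi\leq w$ there, so $(\varphi-w)(p_0)\leq s|\chi(p_0)|\leq C\sqrt\eps\,h$.

The hypotheses are invariant under quadratic rescaling. Hence the finite number $N:=\sup_R R^{-2}\sup_{B_R}(\varphi-w)$ satisfies $N\leq C\theta^{-2}\sqrt\eps\,N$, and $N=0$ if $\eps$ is small.
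\end{proof}

\begin{thm}\label{liou} (Liouville theorem)
Let $F_0$ be bounded, positive on a bounded interval $(-a_0,-\delta_0)$, negative on a bounded interval $(\delta_1,b_0)$, and zero elsewhere, where $0<\delta_0<a_0$ and $0<\delta_1<b_0$. Let $W$ have Lipschitz gradient on $\R^2$, satisfy \eqref{eqW} a.e., and satisfy
\begin{equation}\label{pinch}
-1/\delta_1<\inf Q_W(0,\cdot)\leq\sup Q_W(0,\cdot)<1/\delta_0 .
\end{equation}
Then $W$ is a quadratic polynomial.
\end{thm}

\begin{proof}
In this proof $B:=D^2W$. The hypotheses are symmetric under $W\mapsto-W$, $F_0(t)\mapsto-F_0(-t)$. Equation \eqref{eqW} is also invariant under translations and under the addition of affine functions to $W$.

\smallskip
\emph{Step 1: a family of time intervals.} For $\lambda^-<\lambda^+$ consider
$$E(\lambda^-,\lambda^+):=\int F_0(t)(1+t\lambda^-)_+(1+t\lambda^+)_+\,dt .$$
In the range $-1/\delta_1<\lambda^-<\lambda^+<1/\delta_0$, it is strictly decreasing in each variable. Fix $d=\lambda^+-\lambda^-\in(0,d_0)$, where $d_0:=1/\delta_0+1/\delta_1$. Then $E>0$ when $\lambda^-=-1/\delta_1$, and $E<0$ when $\lambda^+=1/\delta_0$. So there is a unique pair $\lambda^\pm(d)$ with $E=0$. The functions $\pm\lambda^\pm$ are increasing and their sum is $d$, so they are continuous. They extend to $d_0$ by $\lambda^+=1/\delta_0$ and $\lambda^-=-1/\delta_1$.

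For $d<d_0$, let $I_d:=\{t:1+t\lambda^-\geq0,\ 1+t\lambda^+\geq0\}$ and
$$P^+:=\det(\lambda^+\Id-B),\qquad P^-:=\det(B-\lambda^-\Id).$$
We have $d(\Id+tB)=(1+t\lambda^-)(\lambda^+\Id-B)+(1+t\lambda^+)(B-\lambda^-\Id)$. Take the determinant of this $2\times2$ matrix and integrate against $F_0$. The mixed term drops out because $E=0$, and we find
\begin{equation}\label{ident}
\int_{I_d}F_0\det(\Id+tB)\,dt=c^+P^+-c^-P^-,
\end{equation}
where $c^\pm:=d^{-1}\int_{I_d}|tF_0|(1+t\lambda^\mp)\,dt>0$. Put $\omega:=c^+/c^-$ and
$$X:=\{\zeta:\sup Q_W(\zeta,\cdot)\leq\lambda^+\},\qquad Y:=\{\zeta:\inf Q_W(\zeta,\cdot)\geq\lambda^-\}.$$

Let $\zeta\in X$ satisfy \eqref{eqW}. Then $B\leq\lambda^+\Id$ and $I_W(\zeta)\supset I_d\cap\{t<0\}$. If $B$ had an eigenvalue below $\lambda^-$, the integral in \eqref{eqW} would exceed $E=0$. Also, the part of that integral over $t<0$ is positive, so $I_W(\zeta)$ extends beyond $\delta_1$. Hence
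\begin{equation}\label{onX}
B\geq\lambda^-\Id\quad\text{and}\quad\inf Q_W(\zeta,\cdot)>-1/\delta_1\qquad\text{a.e.\ in }X .
\end{equation}
If moreover $\zeta\notin Y$, then $I_W(\zeta)\cap\{t>0\}\subset I_d$, and the left side of \eqref{ident} is at most that of \eqref{eqW}. By this and by symmetry,
\begin{equation}\label{subsuper}
P^-\geq\omega P^+\ \text{ a.e.\ in }X\setminus Y,\qquad P^-\leq\omega P^+\ \text{ a.e.\ in }Y\setminus X .
\end{equation}

\smallskip
\emph{Step 2: two convex functions.} Let $p(\zeta):=\lambda^+\zeta-\nabla W(\zeta)$, $q(\zeta):=\nabla W(\zeta)-\lambda^-\zeta$, and
\begin{align*}
\varphi(p)&:=d\,\sup_\zeta\big(W(\zeta)-\tfrac12\lambda^+|\zeta|^2+p\cdot\zeta\big)-\tfrac12|p|^2,\\
\psi(q)&:=d\,\sup_\zeta\big(\tfrac12\lambda^-|\zeta|^2-W(\zeta)+q\cdot\zeta\big)-\tfrac12|q|^2 .
\end{align*}
The first supremum is attained at $\zeta$ exactly when $\zeta\in X$ and $p=p(\zeta)$. The second is attained at $\zeta$ exactly when $\zeta\in Y$ and $q=q(\zeta)$. Testing both with $\zeta=(p+q)/d$ gives
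\begin{equation}\label{fenchel}
\varphi(p)+\psi(q)\geq p\cdot q,
\end{equation}
with equality if and only if $(p,q)=(p(\zeta),q(\zeta))$ for some $\zeta\in X\cap Y$.

Call $\zeta_0$ \emph{strict for $d$} if $\lambda^-+\eta\leq Q_W(\zeta_0,\cdot)\leq\lambda^+-\eta$ for some $\eta>0$. Suppose there is such a point, and normalize so that $\zeta_0=0$, $W(0)=0$, $\nabla W(0)=0$. Then the suprema are attained, $|\zeta|\leq2|p(\zeta)|/\eta$ on $X$, and $|\zeta|\leq2|q(\zeta)|/\eta$ on $Y$. The functions $\varphi$, $\psi$, $\psi^*$ lie between $|\cdot|^2/K$ and $K|\cdot|^2$, where $K$ depends only on $d/\eta$.

The function $\varphi$ is semiconvex. By the area formula, for a.e.\ $p$ the maximizer $\zeta$ avoids any given null set and has $P^+>0$. For a.e.\ $p$ we therefore have
\begin{equation}\label{hess}
\nabla\varphi(p)=q(\zeta),\qquad D^2\varphi(p)=(B-\lambda^-\Id)(\lambda^+\Id-B)^{-1}.
\end{equation}
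So $\varphi$ is convex by \eqref{onX}, and likewise $\psi$.

Let $O:=\{\varphi>\psi^*\}$. By \eqref{fenchel}, $\varphi\geq\psi^*$ and $O=\R^2\setminus p(X\cap Y)\subset p(X\setminus Y)$. Thus $\det D^2\varphi\geq\omega$ a.e.\ in $O$, by \eqref{subsuper}. Next let $A\subset O$ be a Borel set. Almost every $q\in\partial\psi^*(A)$ has the form $q(\zeta)$ with $\zeta\in Y$ and $p(\zeta)=\nabla\psi(q)\in A$. Then $\zeta\notin X$, so $\det D^2\psi(q)\geq1/\omega$. It follows that $|A|\geq|\partial\psi^*(A)|/\omega$; that is, $M_{\psi^*}\leq\omega\,dp$ in $O$.

Finally, if $O=\emptyset$, then $X\cap Y=\R^2$. Indeed, given $\zeta$, there are $p$ and $q\in\partial\varphi(p)$ with $p+q=d\zeta$, and equality holds in \eqref{fenchel} for this pair.

\smallskip
\emph{Step 3: a continuity argument.} Let $d_*$ be the infimum of those $d\in(0,d_0)$ for which $\lambda^-\Id\leq B\leq\lambda^+\Id$ a.e., with $d_*:=d_0$ if there are none. If $d_*=0$, then $B$ is constant and we are done. So let $d_*>0$.

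\emph{Claim:} No point is strict for $d_*$.

\emph{Proof of Claim:} Otherwise, normalize as in Step 2. The origin is strict, with a fixed $\eta$, for all $d<d_*$ close to $d_*$. Take such a $d$. By symmetry we may assume that $\omega\geq1$. Write $\lambda_*^-$, $Y_*$, $q_*$, $P_*^-$ for the objects attached to $d_*$. Almost every point of $X$ lies in $Y_*$: this is clear if $d_*<d_0$, and it is \eqref{onX} if $d_*=d_0$. By \eqref{onX} and \eqref{subsuper},
\begin{equation}\label{Osmall}
\omega|O\cap B_R|\leq\int_{(X\setminus Y)\cap B_{2R/\eta}}\omega P^+\leq\int_{(Y_*\setminus Y)\cap B_{2R/\eta}}P_*^- .
\end{equation}
Let $\phi$ be a cutoff which equals $1$ on $q_*(B_{2R/\eta})$, is supported in $B_{CR}$, and is $1/R$-Lipschitz. The maps $q_*|_{Y_*}$ and $q|_Y$ cover almost every point of $\R^2$ exactly once, so
$$\int_{Y_*}\phi(q_*)P_*^-=\int_{\R^2}\phi=\int_Y\phi(q)P^- .$$
On $Y$ the two integrands vanish for $|\zeta|>CR$ and differ by at most $C(d_*-d)$. Hence the right side of \eqref{Osmall} is at most $C(d_*-d)R^2$, with $C$ independent of $d$ and $R$. For $d$ close to $d_*$, Lemma \ref{gap} gives $O=\emptyset$. Then $X\cap Y=\R^2$, which contradicts the definition of $d_*$. \emph{End of Claim.}

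\smallskip
\emph{Step 4: conclusion.} By \eqref{pinch} and the claim, $d_*<d_0$. From now on $d=d_*$, so that $X=Y=\R^2$ and $I_W(\zeta)\supset I_d$. For positive $t\in I_W(\zeta)\setminus I_d$ we have $0\leq\Id+tB\leq t(B-\lambda^-\Id)$. So \eqref{eqW} and \eqref{ident} give $P^+\leq CP^-$ a.e.

Suppose that $\sup Q_W(\zeta_0,\cdot)<\lambda^+$ for some $\zeta_0$, and normalize at $\zeta_0$. Then $p(\cdot)$ is onto, $\varphi$ is convex by \eqref{fenchel}, and $0\leq\varphi\leq C|p|^2$. Formula \eqref{hess} still holds, so $\det D^2\varphi\geq c>0$. The convex set $\{\varphi<s\}$ contains $B_{c\sqrt s}$ and has area at most $Cs$, by Theorem \ref{MA}(c). It is therefore contained in $B_{C\sqrt s}$, which means that $\varphi\geq c|p|^2$. Hence $p(\zeta)\cdot q(\zeta)\geq\varphi(p(\zeta))\geq c|p(\zeta)|^2$, and
$$d\,q(\zeta)\cdot\zeta=p\cdot q+|q|^2\geq c|\zeta|^2 .$$
Integrating along radii gives $\inf Q_W(0,\cdot)>\lambda^-$, which contradicts the claim.

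By this and by symmetry, $\sup Q_W(\zeta,\cdot)=\lambda^+$ and $\inf Q_W(\zeta,\cdot)=\lambda^-$ for every $\zeta$. Thus $I_W\equiv I_d$, and $c^+P^+=c^-P^-$ a.e. We finish with Lewy's change of variables, as in Nitsche's proof \cite{Ni} of J\"orgens' theorem. The map $x(\zeta):=\sqrt{c^+}p+\sqrt{c^-}q$ is the gradient of a uniformly convex $C^{1,1}$ function, so it is bi-Lipschitz onto $\R^2$. As a function of $x$, the field $y:=\sqrt{c^+}p-\sqrt{c^-}q$ is Lipschitz. Its derivative is symmetric and has trace $2(c^+P^+-c^-P^-)/\det Dx=0$. So $y$ is harmonic and Lipschitz, hence affine. Then $\zeta$ and $\nabla W$ are affine in $x$, and $W$ is quadratic.
\end{proof}

To pass from a quadratic blow-up to regularity we use a perturbation argument. The standard results do not apply to \eqref{eq}, because $I(z)$ depends on $U$ at all scales. The proof is in the appendix.

\begin{prop}\label{epsreg}
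If $z_0$ is active and one limit $W$ in Lemma \ref{blow} is quadratic, then $U$ is $C^{2,\alpha}$ near $z_0$.
\end{prop}

\begin{thm}\label{main3}
Under Assumption 1, let $\Omega'$ and $\Lambda'$ be the sets of points of $\Omega$ and $\Lambda$ which are interior to a ray. These sets are open and have full measure, and $T:\Omega'\to\Lambda'$ is a homeomorphism with $T,T^{-1}\in C^{0,\alpha}_{loc}$. The transport density is continuous in $\Omega\cup\Lambda$ and is $C^{0,\alpha}_{loc}$ in $\Omega'\cup\Lambda'$. If $\Omega$ or $\Lambda$ is strictly convex, then $\sigma\in C(\R^3)$.
\end{thm}

\begin{proof}
Let $Z$ be the set of active points and let $z_0\in Z$. Blow-ups at $z_0$ exist because $U\in C^{1,1}$. By Lemma \ref{blow} they satisfy the hypotheses of Theorem \ref{liou}. So $U$ is $C^{2,\alpha}$ near $z_0$, by Proposition \ref{epsreg}. By Taylor's formula for small $h$ and by \eqref{Qlip} otherwise, $Q(\cdot,h)$ is $C^{0,\alpha}$ near $z_0$ uniformly in $h$. Hence so are $\kappa^\pm$. Thus $Z$ is open, and \eqref{eq} holds everywhere in $Z$ by continuity.

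The map $(z,t)\mapsto z+te(z)$ is injective and has positive Jacobian on $\{z\in Z,\ -a(z)<t<b(z)\}$. It is therefore a $C^1$ diffeomorphism onto an open set $\mathcal T$. Every point lies on some $R_z$, so Lemma \ref{local} gives $\Omega'=\Omega\cap\mathcal T$ and $\Lambda'=\Lambda\cap\mathcal T$. The endpoints form a null set, being a locally Lipschitz image of the graphs of $-a$ and $b$.

With $J:=\det(\Id+tB(z))$, we have $T(z+te(z))=z+\tau e(z)$, where
$$\int_{-a(z)}^tfJ=\int_0^\tau gJ .$$
On each ray this is a bijection between the parts in $\Omega'$ and in $\Lambda'$. Both sides are locally $C^{0,\alpha}$ in $z$, because the points where the line enters and leaves each convex domain are locally Lipschitz in $z\in Z$. The two sides have positive continuous derivatives in $t$ and in $\tau$. This proves the assertion on $T$. In the same way, $\sigma=J^{-1}\int_{-a}^tFJ$ is $C^{0,\alpha}_{loc}$ in $\mathcal T$. Outside $\mathcal T$ we may take $\sigma=0$, by Lemma \ref{local}.

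Suppose finally that $x_k=z_k+t_ke(z_k)\to x_0$ and $\sigma(x_k)\geq c>0$. By \eqref{ends}, $t_k$ stays away from the endpoints of $I(z_k)$. So along a subsequence $z_k\to z_0$, the point $x_0$ is interior to $R_{z_0}$, and $J(z_k,t_k)$ is bounded below. Then the lengths of $R_{z_k}\cap\Omega$ and $R_{z_k}\cap\Lambda$ are bounded below as well. Hence $R_{z_0}$ meets both $\overline\Omega$ and $\overline\Lambda$ in nondegenerate segments. If $x_0\in\Omega\cup\Lambda$, or if one domain is strictly convex, Lemma \ref{local} gives $x_0\in\mathcal T$. This proves the continuity statements.
\end{proof}

\begin{prop}\label{sharp}
There are positive continuous densities on two disjoint closed boxes in $\R^3$ for which $T$ is not continuous in any open set.
\end{prop}

\begin{proof}
Let $D=(-1,1)^2$, $\Omega=D\times(-2,-1)$ and $\Lambda=D\times(1,2)$. Let $U$ vanish outside $D$ and be small in $C^{1,1}$. Put $v:=\nabla U/\sqrt{1-|\nabla U|^2}$, so that $Dv=A(\nabla U)D^2U$ with $A$ smooth and positive definite. The bi-Lipschitz map $\Phi(z,t):=(z+tv(z),t)$, $|t|\leq2$, preserves both boxes and sends vertical segments into the rays of \eqref{ext}. Its Jacobian is $J=1+th+t^2k$, where $h:=\operatorname{div}v$ and $k:=\det Dv$.

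Choose a polynomial $\beta$ with $\int_1^2\beta=-3$ and $\int_1^2t\beta=\int_1^2t^2\beta=0$. Set $f:=1$ and $g\circ\Phi:=1+h(z)\beta(t)$. Then almost every ray is balanced. So $T(\Phi(z,t))=\Phi(z,\tau)$, where $\tau=\tau(t,h,k)$ solves $\int_{-2}^tJ=\int_1^\tau(1+h\beta)J$. The function $\partial_k\tau$ vanishes at $t=-2,-1$, and equals $-3(t+1)(t+2)$ when $h=k=0$. It is thus positive on $(-2,-1)$ for small $h,k$. It suffices to make $h$ continuous and $k$ essentially discontinuous at a dense sequence of distinct points $z_j\in D$.

Let $w$ be compactly supported, smooth away from $0$, and equal near $0$ to the classical example $\xi_1\xi_2\sin\log\log(1/|\xi|)$. Then $D^2w=E\sin\log\log(1/|\xi|)+o(1)$, where $\tr E=0\neq\det E$. Let $U=\sum_jU_j$, with
$$U_j(z):=c_j\,w\big(A_j^{-1/2}(z-z_j)/\rho_j\big),\qquad A_j:=A\Big(\sum_{i<j}\nabla U_i(z_j)\Big).$$
Choose $\rho_j$ so that $U_j$ is supported in $D\setminus\{z_1,\dots,z_{j-1}\}$, and $c_j>0$ so that the $C^{1,1}$ norms have a small sum. Then $A(\nabla U(z_j))=A_j$. So each term $\tr(A(\nabla U)D^2U_j)$ is continuous, and hence $h$ is. Since $D^2(U-U_j)$ is continuous at $z_j$ and $\det E\neq0$, the function $k$ has no essential limit at $z_j$.
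\end{proof}

\section{Analysis of the singular set in the plane}\label{S4}

\noindent\textbf{Assumption 2:} The open sets $\Omega,\Lambda\subset\R^2$ have boundaries of finite length, $f$ is continuous in $\Omega$, and $g$ is continuous in $\Lambda$.\\

The two sets may overlap or coincide. In this section, limits of $\sigma$ and $T$ are taken along the set $G$ of Theorem \ref{structure}. The representatives defined by essential upper limits (componentwise for $T$) have the same limits, and the theorems refer to them.

\begin{dfn}
A line is \emph{exceptional} if it meets $\partial\Omega\cup\partial\Lambda$ in a set of positive length. A ray is \emph{admissible} if it is not contained in an exceptional line.
\end{dfn}

\noindent There are at most countably many exceptional lines. When an admissible ray $R$ is fixed, we use coordinates $(z,t)$ in which $R\subset\{z=0\}$ is oriented upward. Since $F$ is continuous at a.e.\ point of $R$,
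\begin{equation}\label{L1}
\int_R\sup_{|z|\leq\delta}|F(z,t)-F(0,t)|\,dt\to0\qquad\text{as }\delta\to0 .
\end{equation}

\begin{rem}\label{limits}
Let $x_k\in G$ converge to $x_0$. The following facts come from \eqref{ends} and from the stability of calibrated segments under limits.\\
(a) If $x_0$ is not interior to a ray, then $\sigma(x_k)\to0$.\\
(b) If $x_0$ is interior to $R$ and the rays through $x_k$ have length bounded below, then their directions converge to that of $R$. In any case, the component of $V(x_k)$ normal to $R$ tends to $0$.\\
(c) Let $x_0$ be interior to an admissible ray $R$, and let $x_k$ stay away from the endpoints of its ray, as it does if $\sigma(x_k)\geq c>0$. Normalize the profiles by $J_k(x_k)=1$. Then a subsequence of them converges to a profile on a subsegment of $R$ which has $x_0$ in its interior.
\end{rem}

\begin{lem}\label{comp}
Let $(J,m)$ be a profile on $[t_1,t_2]$, with $J>0$ on the closed interval. Let $\ell\geq0$ be affine, and let $\mu'=F\ell$ with $\mu(t_1),\mu(t_2)\geq0$. Then $\mu\geq m\ell/J$.
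\end{lem}

\begin{proof}
The quotient $\ell/J$ is monotone. Integrating $\mu'=m'\ell/J$ by parts gives
$$\mu(t)-\frac{m\ell}J(t)=\mu(t_1)-\int_{t_1}^tm\,(\ell/J)'=\mu(t_2)+\int_t^{t_2}m\,(\ell/J)' ,$$
and one of the last two expressions is non-negative.
\end{proof}

\begin{lem}\label{beam} (Foliation between two rays)
Let $R$ be admissible, and let $R_k\neq R$ be rays which converge to a subsegment $\{0\}\times I$ of $R$ from the side $z>0$. There is a null set $N\subset I$ with the following property. Let $t_1<t_2$ be interior points of $I$ outside $N$, with $F(0,t_1)>0>F(0,t_2)$. Suppose that $\{0\}\times[t_1,t_2]$ carries a profile $(J,m)$ with $J>0$ on $[t_1,t_2]$ and $m>0$ on $(t_1,t_2)$. Then for large $k$, the trapezoid $D_k$ between $R$ and $R_k$ over $[t_1,t_2]$ is foliated by calibrated segments from its bottom to its top.
\end{lem}

\begin{proof}
By Remark \ref{limits}(b), $V$ has zero normal trace on the lateral sides of $D_k$. So we can choose $N$ such that $F$ is continuous near $(0,t_i)$, almost every point of $\{t=t_i\}$ lies in $G$, and
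\begin{equation}\label{green}
\int_{D_k}(V\cdot\nabla\phi+F\phi)=\int_0^{q_k}v_2\,\phi(\cdot,t_2)-\int_0^{p_k}v_1\,\phi(\cdot,t_1)
\end{equation}
for all $k$ and all Lipschitz $\phi$. Here $p_k$ and $q_k$ are the widths of the bottom and the top, and $v_i$ is the vertical component of $V(\cdot,t_i)$.

A ray of the family in Theorem \ref{structure} cannot end in an open set where $F>0$, since $m$ increases there. Similarly, it cannot start in an open set where $F<0$. So the rays through the bottom and the top have length bounded below, and Remark \ref{limits}(b) gives $0\leq v_i\leq C$ for large $k$.

Let $\ell_1:=(t_2-t)/(t_2-t_1)$ and $\ell_2:=1-\ell_1$. The number $\int F(0,t)\ell_i\,dt=-\int m(\ell_i/J)'$ is positive for $i=1$ and negative for $i=2$. On $[0,p_k]\times[0,q_k]$ define
$$\Psi(p,q):=\int_0^pv_1-\int_0^qv_2+\int_{t_1}^{t_2}\int_0^{p\ell_1+q\ell_2}F\,dz\,dt .$$
By \eqref{L1}, for large $k$ its difference quotients lie in $[c,C]$ with respect to $p$ and in $[-C,-c]$ with respect to $q$. Also $\Psi(0,0)=0$, and $\Psi(p_k,q_k)=0$ by \eqref{green}. Hence $\{\Psi=0\}$ is the graph of an increasing function $q(p)$ onto $[0,q_k]$, which is bi-Lipschitz uniformly in $k$.

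The map $X(p,t):=(p\ell_1+q(p)\ell_2,\,t)$ is bi-Lipschitz onto $D_k$, with Jacobian $\ell:=\ell_1+q'(p)\ell_2$. Set
$$\mu(p,t):=v_1(p)+\int_{t_1}^tF(X)\,\ell\,dt' .$$
The identity $\Psi(p,q(p))=0$ says that $\mu(p,t_2)=v_2(q(p))q'(p)\geq0$ for a.e.\ $p$.

We claim that $\mu>0$ for $t_1<t<t_2$ when $k$ is large. Within a fixed distance $\delta$ of $t_1$ or $t_2$, this follows from the sign of $F$. For the remaining $t$, replace $F(X)$ by $F(0,t)$ in the definition of $\mu$. By \eqref{L1}, this changes $\mu$ by at most some $\eta_k\to0$. Adding $\eta_k$ and applying Lemma \ref{comp}, we get $\mu\geq m\ell/J-2\eta_k$. This is positive on $[t_1+\delta,t_2-\delta]$ for large $k$.

Define $\tilde V$ by $\tilde V\circ X:=\mu\,\partial_tX/\ell$. An integration by parts in $t$ shows that $\tilde V$ also satisfies \eqref{green}. Its direction $\tilde e$ is a Lipschitz unit field with $(D\tilde e)\tilde e=0=(D\tilde e)^{\mathsf T}\tilde e$. In the plane this forces $D\tilde e$ to be symmetric, so $\tilde e=\nabla\tilde u$ for some $\tilde u$. Testing \eqref{green} with $\tilde u$ and with $u$, we find, with integrals over $D_k$,
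$$\int|\tilde V|=\int\tilde V\cdot\nabla\tilde u=\int V\cdot\nabla\tilde u\leq\int|V|=\int V\cdot\nabla u=\int\tilde V\cdot\nabla u\leq\int|\tilde V| .$$
Since $\tilde V\neq0$ a.e., we have $\nabla u=\tilde e$ a.e.\ in $D_k$. So every segment $X(p,\cdot)$ is calibrated.
\end{proof}

\begin{prop}\label{onesided}
At every interior point $(0,t_0)$ of an admissible ray, $\sigma$ has a limit $s^\pm(t_0)$ from each half-plane $\{\pm z>0\}$.
\end{prop}

\begin{proof}
Let $s$ be the upper limit from $\{z>0\}$; we may assume that $s>0$. By Remark \ref{limits}(c), there are rays $R_k$ on this side whose profiles converge to a profile $(J,m)$ on an interval $I$, with $J(t_0)=1$ and $m(t_0)=s$. Let $N$ be given by Lemma \ref{beam}. Since $m$ is Lipschitz and $m'=FJ$, it maps $N\cup\{F(0,\cdot)=0\}$ to a null set. Take $M\in(0,s)$ outside this set, and let $(t_1,t_2)$ be the component of $\{m>M\}$ which contains $t_0$.

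Lemma \ref{beam} applies to the profile $(J,m-M)$. So all points of $\{z>0\}$ near $(0,t_0)$ lie on rays which cross the strip $\{t_1\leq t\leq t_2\}$. Along any sequence of such points in $G$ tending to $(0,t_0)$, a subsequence of the profiles converges to a profile $(\tilde J,\tilde m)$ on an interval containing $[t_1,t_2]$. Lemma \ref{comp} gives $\tilde m/\tilde J\geq s-M$ at $t_0$. Letting $M\to0$, we see that the lower limit is also $s$.
\end{proof}

\begin{rem}\label{traces}
Being limits, the functions $s^\pm$ are continuous in the interior of the ray. Every profile obtained as a limit from the side $\pm$ satisfies $m/J=s^\pm$ inside its interval. By \eqref{ends}, each component of $\{s^\pm>0\}$ therefore carries a profile with $m/J=s^\pm$. On that component $J$ is determined up to a factor, since $(s^\pm)'+s^\pm J'/J=F$.
\end{rem}

\begin{dfn}
An admissible ray is \emph{grazing} if $s^+\not\equiv s^-$. We denote by $S$ the union of the grazing rays and the exceptional lines.
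\end{dfn}

\begin{thm}\label{main2}
Under Assumption 2, $\sigma$ is continuous at every point of $\R^2\setminus S$. There are at most countably many grazing rays. At each interior point of such a ray, $\sigma$ has a limit from either side, and along the ray $f-g$ takes the signs $+,-,+,-$ in this order.
\end{thm}

\begin{proof}
The assertions on limits follow from Remark \ref{limits}(a) and Proposition \ref{onesided}. Let $\eps>0$. Each interior point of an admissible ray $R$ is the center of a disc in which $\sigma$ oscillates by less than $\eps$ on each side of $R$. In this disc no other ray has a point with $|s^+-s^-|>\eps$. Countably many such discs cover all these interior points. Letting $\eps\to0$, we conclude that the grazing rays are countable.

Let $R$ be an admissible ray on which the pattern $+,-,+,-$ does not occur. Let $A$ be the set of its interior points outside $\partial\Omega\cup\partial\Lambda$ at which $F\neq0$. We claim that $s^\pm>0$ on $A$. Suppose that $F\geq c>0$ in the disc of radius $3\delta$ about $(0,t_0)$. On either side of $R$, the points of $G$ near $(0,t_0-\delta)$ lie on rays which do not end in this disc. These rays are almost vertical, and they cross $\{t=t_0\}$ with $\sigma\geq c\delta/4$. The case $F<0$ is symmetric, and the claim follows.

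By Remark \ref{traces}, each component of $\{s^\pm>0\}$ contains a point where $F>0$ followed by one where $F<0$, and $A$ accumulates at both of its ends. So $\{s^+>0\}$ and $\{s^->0\}$ have at most one component each, and both equal the interior of the convex hull of $A$. Apply Lemma \ref{comp} on the components of $\{m>M\}$ for one of the two profiles, and let $M\to0$. This gives $s^+\geq s^-$, and symmetrically $s^-\geq s^+$. So $R$ is not grazing.
\end{proof}

\begin{thm}\label{map2}
Under Assumption 2, suppose that $\Lambda$ is convex. Then $T$ is continuous at every point of $(\Omega\cap\Lambda)\setminus S$, and it has one-sided limits at the points of $\Omega\setminus\partial\Lambda$ which are interior to a grazing ray. The discontinuities of $T$ in $\Omega$ are contained in countably many Lipschitz curves.
\end{thm}

\begin{proof}
Let $x_0\in\Omega\setminus\partial\Lambda$, and let $x_k\to x_0$ with $x_k\in G$. Since $J$ is affine and non-negative, \eqref{Tformula} gives
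\begin{equation}\label{short}
\int_t^{T(t)}g(t')\,\frac{T(t)-t'}{T(t)-t}\,dt'\leq\sigma(t).
\end{equation}
In particular, if $x_0\in\Lambda$ and $\sigma(x_k)\to0$, then $T(x_k)\to x_0$.

Suppose that $x_0=(0,t_0)$ is interior to an admissible ray and that $x_k\in\{z>0\}$. If $s^+(t_0)=0$, then $F(x_0)=0$ by the previous proof. So $x_0\in\Lambda$ and $T(x_k)\to x_0$. If $s^+(t_0)>0$, every cluster point $(0,\tau)$ of $T(x_k)$ satisfies $\int_{t_0}^\tau gJ=m(t_0)$ for a limit profile on some interval $[t_1,t_2]\ni\tau$. By Remark \ref{traces}, the normalized $J$ and $m(t_0)$ depend only on $s^+$. Moreover,
$$0<m(t_0)<m(t_0)+\int_{t_0}^{t_2}fJ=\int_{t_0}^{t_2}gJ .$$
Since $\Lambda$ is convex, it follows that $(0,\tau)\in\Lambda$, and so $\tau$ is unique. Thus $T$ has one-sided limits at $x_0$, and they agree if the ray is not grazing.

If $x_0$ is not interior to a ray, then $\sigma(x_k)\to0$, which settles the case $x_0\in\Lambda$. It remains to consider $x_0\in\Omega\setminus\overline\Lambda$. In this set $u(x)=\max_{y\in\overline\Lambda}(u(y)-|x-y|)$ is locally semiconvex, so it is differentiable outside countably many Lipschitz curves \cite{Za}. Let $u$ be differentiable at $x_0\notin S$. The cluster points of $T(x_k)$ lie in $\overline\Lambda$ and on the half-line $x_0+\R_+\nabla u(x_0)$. This half-line is not on an exceptional line, so it either meets $\overline\Lambda$ at a single point or enters $\Lambda$. In the second case, \eqref{short} shows that the only cluster point is the point of entry. Hence $T$ is continuous at $x_0$.
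\end{proof}

\begin{cor}\label{cor2}
Let $\Omega\subset\Lambda\subset\R^2$ be convex, and let $f$ and $g$ be continuous in them. Then $T$ and $\sigma$ are continuous in $\Omega$ except for jumps across countably many rays. They are continuous in all of $\Omega$ if $f-g$ takes the signs $+,-,+,-$ on no line, and in particular if $\{f>g\}$ or $\{f<g\}$ is convex.
\end{cor}

\begin{proof}
An exceptional line supports $\Omega$ or $\Lambda$, so it does not meet $\Omega$. Apply Theorems \ref{main2} and \ref{map2}, noting from their proofs that both functions are continuous at the points of $\Omega$ which are not interior to a ray.
\end{proof}

\begin{rem}\label{jump}
Grazing rays can occur with exactly three sign changes, even for smooth data. For $t\leq0$ let $u:=\min\{\rho,3\}-3$, where $\rho$ is the distance to the half-line $\{z\leq0,\ t=-3\}$. Write $z=r\sin\vartheta$ and $t+3=r\cos\vartheta$, and take $0\leq\Psi\in C_c^\infty(1,2)$ with $\Psi\not\equiv0$. Let $\chi,\zeta\geq0$ be smooth, with $\chi(\vartheta)=1$ for $\vartheta\leq0$, $\chi(\vartheta)=0$ for $\vartheta\geq\pi/4$, $\zeta(z)=1$ for $z\geq0$, and $\zeta(z)=0$ for $z\leq-1/2$. Set $F:=\zeta\chi\Psi'(r)/r$ for $-3<t\leq0$ and $F:=0$ for $t\leq-3$. Extend $u$ and $F$ as odd functions of $t$.

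In $\{z>0,\ t<0\}$ the rays are radial, and they carry the profiles $(r,\chi\Psi)$. In $\{z<0\}$ they are vertical, $J=1$, and for $-3<t\leq0$,
$$m=\zeta(z)\Big(\frac{\Psi(r)}{t+3}+\int_{-3}^t\frac{\Psi(r)}{(t'+3)^2}\,dt'\Big)\geq0 .$$
Hence $u$ is a potential for $f=1+F$ and $g=1$ on a large disc, provided $\Psi$ is small. For $|t|<1$, the limit of $\sigma$ at $(0,t)$ is $0$ from the right and $\int\Psi r^{-2}dr>0$ from the left. By \eqref{Tformula}, $T$ jumps there as well.
\end{rem}

\section{Open problems}\label{S5}

\noindent 1. We have not proved Theorem \ref{main3} for $n\geq4$. The dimension is essential in \eqref{ident}, where one condition on $\lambda^\pm$ removes the only mixed term. For $n\geq4$ there are $n-2$ such terms, and we do not know whether Theorem \ref{liou} holds.

\medskip
\noindent 2. For H\"older densities with overlapping supports in $\R^3$, we do not know whether $T$ is continuous at almost every point. Lemma \ref{beam} uses the fact that two rays separate a planar strip.

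\medskip
\noindent 3. Is the number of grazing rays locally finite when $f$ and $g$ are real analytic on a common convex planar domain?

\section{Appendix}

The iteration below follows Caffarelli \cite{Ca}. The use of sliding paraboloids for an equation which is elliptic only near one quadratic polynomial follows Savin \cite{Sa}.

We say that $z$ is an \emph{upper contact point} of $w$ in a ball, with opening $K$, if
$$w(z')\leq w(z)+\nabla w(z)\cdot(z'-z)+\tfrac K2|z'-z|^2$$
for all $z'$ in the ball. \emph{Lower contact points} are the upper contact points of $-w$.

\begin{lem}\label{flat}
Let $Lw=\tr(AD^2w)$, where $A$ is a constant symmetric $2\times2$ matrix and $c_0\Id\leq A\leq\Id/c_0$. There are $\theta,\gamma\in(0,1/4)$ and $K$, depending only on $c_0$ and $\alpha$, with the following property. Let $w\in C^{1,1}(\overline{B_1})$, $|w|\leq1$, and $\beta\in\R$. Suppose that $Lw\geq\beta-\gamma$ at a.e.\ upper contact point in $B_{1/2}$, and that $Lw\leq\beta+\gamma$ at a.e.\ lower one, contact being in $B_1$ with opening $K$. Then $|w-P|\leq\theta^{2+\alpha}$ in $B_\theta$ for some quadratic polynomial $P$.
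\end{lem}

\begin{proof}
Let $|\xi|_*^2:=A^{-1}\xi\cdot\xi$. For $k\geq k_0(c_0)$ and $\xi\in B_{1/3}$, the maximum of $w-\frac k2|\cdot-\xi|_*^2$ is attained in $B_{1/2}$, within $Ck^{-1/2}$ of $\xi$. Let $\Gamma_k^+$ be the set of all these maximum points. The Lipschitz map $z\mapsto z-A\nabla w(z)/k$ sends $\Gamma_k^+$ onto $B_{1/3}$, so $|\Gamma_k^+|>0$. Define $\Gamma_k^-$ in the same way from $-w$.

We fix a large $k$ below and take $K:=k^2/c_0$, so that the hypothesis applies on $\Gamma_{k_0}^\pm$, $\Gamma_k^\pm$ and $\Gamma_{k^2}^\pm$. On $\Gamma_{k_0}^\pm$ it gives $|\beta|\leq C$. On $\Gamma_k^+$, the derivative of the map above has non-negative eigenvalues. So its Jacobian is at most $(1-Lw/(2k))^2\leq1+C/k$. Therefore $|B_{1/3}\setminus\Gamma_k^+|\leq Ck^{-1/2}$, and similarly for $\Gamma_k^-$.

Now let
$$v^+(\xi):=\max\big(w-\tfrac{k^2}2|\cdot-\xi|_*^2\big),\qquad v^-(\xi):=\min\big(w+\tfrac{k^2}2|\cdot-\xi|_*^2\big),$$
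so that $-1\leq v^-\leq w\leq v^+\leq1$. At $z\in\Gamma_k^+\cap\Gamma_k^-$ we have $|w(z')-w(z)|\leq C\sqrt k|z'-z|+Ck|z'-z|^2$, and hence $v^+(z)-v^-(z)\leq C/k$. Thus
$$\int_{B_{1/3}}(v^+-v^-)\leq Ck^{-1/2}.$$

For a.e.\ $\xi\in B_{1/3}$, the hypothesis holds at the corresponding maximum point $z$, and $D^2v^+(\xi)\geq D^2w(z)$. Since $v^+$ is semiconvex, $Lv^+\geq\beta-\gamma$ in distributions. Likewise $Lv^-\leq\beta+\gamma$. Let $\phi$ be a fixed mollifier, supported in $B_{1/12}$ and radial for $|\cdot|_*$. The mean value inequalities for $v^\pm$ give
$$\Big|w-w*\phi+\frac\beta4\int|\xi|_*^2\phi\Big|\leq C(\gamma+k^{-1/2})\qquad\text{in }B_{1/4}.$$
As $|D^3(w*\phi)|\leq C$, there is a quadratic $P$ with $|w-P|\leq C(\theta^3+\gamma+k^{-1/2})$ in $B_\theta$. Choose first $\theta$, and then $\gamma$ and $k$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{epsreg}]
For a symmetric matrix $M$, let $\bar\lambda(M)$ be its largest eigenvalue. Put $\det_+M:=\det M$ if $M\geq0$, and $\det_+M:=0$ otherwise. Define
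\begin{align*}
\cF(z,M,\kappa)&:=\int_{\{r>0,\ r\kappa\leq1\}}f(z-re(z))\,{\det}_+(\Id-rM)\,dr,\\
\cG(z,M,\kappa)&:=\int_{\{r>0,\ r\kappa\leq1\}}g(z+re(z))\,{\det}_+(\Id+rM)\,dr .
\end{align*}
Equation \eqref{eq} reads $\cF(z,B,\kappa^+)=\cG(z,B,\kappa^-)$. The integrands are supported in a fixed compact subset of $(0,\infty)$. For $z$ near $z_0$ and bounded $M$ and $\kappa$, we have the following properties.
\begin{itemize}
\item[(i)] $\cF$ and $\cG$ are $C^{0,\alpha}$ in $z$, because the line through $z_0$ crosses both convex domains.
\item[(ii)] Both are nonincreasing in $\kappa$, and $-\cF$ and $\cG$ are nondecreasing in $M$.
\item[(iii)] Both are $C^{1,1}$ in $M$, and $-D_M\cF\geq c\,\cF\,\Id$. Indeed, $-D_M\cF$ is the integral of $rf\operatorname{cof}(\Id-rM)$ over $\{r\max(\kappa,\bar\lambda(M))\leq1\}$, and $\cG$ is similar.
\item[(iv)] With $\lambda=\bar\lambda(M)$ we have $|\partial_\kappa\cF|\leq C(\kappa-\lambda)_+$, and hence
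$$|\cF(z,M,\kappa)-\cF(z,M,\kappa')|\leq C\big|(\kappa-\lambda)_+^2-(\kappa'-\lambda)_+^2\big| .$$
The same holds for $\cG$ with $\lambda=\bar\lambda(-M)$.
\end{itemize}
Let $M_0:=D^2W$. Then $\bar\lambda(M_0)\leq\kappa^+(z_0)$, and $\cF(z_0,M_0,\kappa^+(z_0))>0$ because $z_0$ is active. So there is $\delta>0$ such that
\begin{equation}\label{ell}
\cF(z,M,\kappa)\geq\delta\qquad\text{if }|z-z_0|+|M-M_0|\leq\delta\text{ and }\kappa\leq\kappa^+(z_0)+\delta .
\end{equation}
Through (iii), this fixes an ellipticity constant $c_0$, and hence the constants $\theta,\gamma,K$ of Lemma \ref{flat}. Below, $C$ may depend on these.

We choose in turn a small $\eps$, a large integer $j_0$, and a small $\rho\leq\eps$ from the blow-up sequence. Let $r_j:=\theta^j\rho$ and $\eps_j:=\eps\theta^{j\alpha}$, and let $|z_1-z_0|\leq r_{j_0}$. We shall find quadratic polynomials $P_j$ with
\begin{equation}\label{ind}
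|U-P_j|\leq\eps_jr_j^2\qquad\text{in }B_{r_j}(z_1)
\end{equation}
for all $j\geq0$. By Campanato's characterization of H\"older spaces, this proves the proposition. For $j\leq j_0$ and $\rho$ small, \eqref{ind} holds with the polynomial given by the blow-up.

Assume \eqref{ind} up to some $j\geq j_0$. Put $w:=U-P_j$, $\Xi_1:=\Xi(z_1)$ and $M_j:=\Xi_1D^2P_j\,\Xi_1$. Comparing consecutive polynomials gives $|M_j-M_0|\leq C\eps$ and
\begin{equation}\label{allscales}
|w|\leq C\eps(s/\rho)^\alpha s^2\quad\text{in }B_s(z_1),\qquad r_j\leq s\leq\rho .
\end{equation}
From now on, contact points are points of $B_{r_j/2}(z_1)$, with contact in $B_{r_j}(z_1)$ and opening $K\eps_j$. By the first paragraph of the proof of Lemma \ref{flat}, both kinds have positive measure. At any of them $|\nabla w|\leq C\eps_jr_j$.

The denominator of $Q(z,h)$ is $|\Xi_1^{-1}h|^2\big(1+O(r_j+|h|)\big)$. So at every contact point $z$, \eqref{allscales} gives
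\begin{equation}\label{mid}
\pm Q(z,h)\leq\bar\lambda(\pm M_j)+C\eps(|h|/\rho)^\alpha\qquad\text{for }r_j/2\leq|h|\leq\rho/2 .
\end{equation}
At an upper contact point we also have
\begin{equation}\label{near}
Q(z,h)\leq\bar\lambda(M_j)+C\eps_j\qquad\text{for }|h|<r_j/2 .
\end{equation}
Let $\kappa_j^\pm(z):=\sup_{|h|\geq r_j/2}(\pm Q(z,h))$. Fix one contact point $\bar z$ and put $\bar\kappa^\pm:=\kappa_j^\pm(\bar z)$. By \eqref{mid} and \eqref{Qlip}, $\bar\kappa^+\leq\kappa^+(z_0)+C\eps+C\theta^{j_0}$. Hence \eqref{ell} applies to $(z_1,M_j,\bar\kappa^+)$.

\smallskip
\emph{Claim:} If $z$ is a contact point, $|M-M_j|\leq C\eps_j$ and $\lambda=\bar\lambda(\pm M)$, then
$$\big|(\kappa_j^\pm(z)-\lambda)_+^2-(\bar\kappa^\pm-\lambda)_+^2\big|\leq C(\eps^{1-\alpha}\eps_j+\theta^j).$$

\emph{Proof of Claim:} For $|h|\geq r_j/2$, let $y:=(\pm Q(z,h)-\lambda)_+$ and $\bar y:=(\pm Q(\bar z,h)-\lambda)_+$. By \eqref{Qlip}, $|y-\bar y|\leq Cr_j/|h|$. If $|h|\geq\rho/2$, this gives $|y^2-\bar y^2|\leq C\theta^j$. Otherwise $y+\bar y\leq C\eps(|h|/\rho)^\alpha$ by \eqref{mid}, and
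$$|y^2-\bar y^2|\leq(y+\bar y)^{2-\alpha}|y-\bar y|^\alpha\leq C\eps^{2-\alpha}(r_j/\rho)^\alpha=C\eps^{1-\alpha}\eps_j .$$
Take the supremum over $h$. \emph{End of Claim.}

\smallskip
For symmetric $X$, let $M(X):=M_j+\Xi_1X\Xi_1$ and
$$\mathcal E(X):=\cG(z_1,M(X),\bar\kappa^-)-\cF(z_1,M(X),\bar\kappa^+),\qquad A:=D\mathcal E(0).$$
By (ii), (iii) and \eqref{ell}, $c_0\Id\leq A\leq\Id/c_0$.

Let $z$ be an upper contact point at which \eqref{eq} holds. Let $X\geq D^2w(z)$ with $|X|\leq K'\eps_j$, where $K'$ is a large constant depending only on $K$ and $c_0$. Then $B(z)\leq M(X)+Cr_j\Id$ and $\kappa^-(z)\geq\kappa_j^-(z)$. So (i)--(iii) give
$$\cG(z_1,M(X),\kappa_j^-(z))-\cF(z_1,M(X),\kappa^+(z))\geq-Cr_j^\alpha .$$
By (iv) and \eqref{near}, replacing $\kappa^+(z)$ by $\kappa_j^+(z)$ costs at most $C\eps_j^2$. By (iv) and the claim, we may then replace $\kappa_j^\pm(z)$ by $\bar\kappa^\pm$. Linearizing $\mathcal E$ costs another $C\eps_j^2$. Altogether,
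\begin{equation}\label{lin}
\tr(AX)+\mathcal E(0)\geq-C\big(\eps^{1-\alpha}\eps_j+\theta^j+r_j^\alpha\big)\geq-\gamma\eps_j .
\end{equation}
The last inequality holds once $\eps^{1-\alpha}$, $\theta^{j_0(1-\alpha)}/\eps$ and $\rho^\alpha/\eps$ are small. Symmetrically, at a.e.\ lower contact point, $\tr(AX)+\mathcal E(0)\leq\gamma\eps_j$ whenever $X\leq D^2w(z)$ and $|X|\leq K'\eps_j$.

Taking $X=\pm K\eps_j\Id$ gives $|\mathcal E(0)|\leq(2K/c_0+1)\eps_j$. At an upper contact point, $D^2w\leq K\eps_j\Id$. If $D^2w$ had eigenvalues below $-K'\eps_j$, raising them to $-K'\eps_j$ would produce a matrix $X$ which violates \eqref{lin}, by the choice of $K'$. Hence \eqref{lin} holds with $X=D^2w(z)$, and the reverse inequality holds at a.e.\ lower contact point.

Lemma \ref{flat} now applies to $w(z_1+r_j\,\cdot)/(\eps_jr_j^2)$, with $\beta=-\mathcal E(0)/\eps_j$. It yields \eqref{ind} for $j+1$.
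\end{proof}

\begin{thebibliography}{99}

\bibitem{Am} L. Ambrosio, \emph{Lecture notes on optimal transport problems}, Lecture Notes in Math. 1812, Springer, 2003, 1--52.

\bibitem{BBD} G. Bouchitt\'e, G. Buttazzo and L. De Pascale, \emph{The Monge-Kantorovich problem for distributions and applications}, arXiv:1312.5453.

\bibitem{Ca} L. A. Caffarelli, \emph{Interior a priori estimates for solutions of fully nonlinear equations}, Ann. of Math. 130 (1989), 189--213.

\bibitem{CFM} L. A. Caffarelli, M. Feldman and R. J. McCann, \emph{Constructing optimal maps for Monge's transport problem as a limit of strictly convex costs}, J. Amer. Math. Soc. 15 (2002), 1--26.

\bibitem{CLLLW} S. Chen, Q.-R. Li, Y. Li, J. Liu and X. Wu, \emph{Hausdorff dimension of the singular set in optimal transport}, arXiv:2610.28228.

\bibitem{CI} M. Colombo and E. Indrei, \emph{Obstructions to regularity in the classical Monge problem}, arXiv:1311.5868.

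\bibitem{DP} L. De Pascale and A. Pratelli, \emph{Regularity properties for Monge transport density and for solutions of some shape optimization problem}, Calc. Var. 14 (2002), 249--274.

\bibitem{DF} G. De Philippis and A. Figalli, \emph{Partial regularity for optimal transport maps}, Publ. Math. IH\'ES 121 (2015), 81--112.

\bibitem{Dw} S. Dweik, \emph{Lack of regularity of the transport density in the Monge problem}, arXiv:1704.07180.

\bibitem{EG} L. C. Evans and W. Gangbo, \emph{Differential equations methods for the Monge-Kantorovich mass transfer problem}, Mem. Amer. Math. Soc. 137 (1999), no. 653.

\bibitem{FM} M. Feldman and R. J. McCann, \emph{Uniqueness and transport density in Monge's mass transportation problem}, Calc. Var. 15 (2002), 81--113.

\bibitem{Fi} A. Figalli, \emph{The Monge-Amp\`ere equation and its applications}, European Mathematical Society, 2017.

\bibitem{FGP} I. Fragal\`a, M. S. Gelli and A. Pratelli, \emph{Continuity of an optimal transport in Monge problem}, J. Math. Pures Appl. 84 (2005), 1261--1294.

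\bibitem{Il} T. Ilmanen, \emph{The level-set flow on a manifold}, Proc. Sympos. Pure Math. 54, Part 1 (1993), 193--204.

\bibitem{In} E. Indrei, \emph{Free boundary regularity in the optimal partial transport problem}, J. Funct. Anal. 264 (2013), 2497--2528.

\bibitem{LSW1} Q.-R. Li, F. Santambrogio and X.-J. Wang, \emph{Regularity in Monge's mass transfer problem}, J. Math. Pures Appl. 102 (2014), 1015--1040.

\bibitem{LSW2} Q.-R. Li, F. Santambrogio and X.-J. Wang, \emph{Continuity for the Monge mass transfer problem in two dimensions}, Arch. Ration. Mech. Anal. 231 (2019), 1045--1071.

\bibitem{Mo} C. Mooney, \emph{Partial regularity for singular solutions to the Monge-Amp\`ere equation}, Comm. Pure Appl. Math. 68 (2015), 1066--1084.

\bibitem{Ni} J. C. C. Nitsche, \emph{Elementary proof of Bernstein's theorem on minimal surfaces}, Ann. of Math. 66 (1957), 543--544.

\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

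\bibitem{TW} N. S. Trudinger and X.-J. Wang, \emph{On the Monge mass transfer problem}, Calc. Var. 13 (2001), 19--31.

\bibitem{Za} L. Zaj\'{\i}\v{c}ek, \emph{On the differentiation of convex functions in finite and infinite dimensional spaces}, Czechoslovak Math. J. 29 (1979), 340--348.

\end{thebibliography}

\end{document}
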